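\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}[Cor]{Lemma}
\newtheorem{Prop}[Cor]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Cor]{Remark}

\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\Qb}{\overline{\bf Q}}
\newcommand{\Ag}{{\mathcal A}_g}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Effective Andr\'e-Oort for non-compact curves]{A short proof of
effective Andr\'e-Oort for non-compact curves in Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G10, 11G15, 11G18, 11G50, 11J86}

\begin{abstract}
Binyamini and Masser showed that the special points on a non-compact,
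non-special curve in a Hilbert modular variety can be determined effectively,
provided that the genus is two or odd and the generic abelian variety is
simple. Their argument uses Andr\'e's G-function method and an effective
Pila-Wilkie theorem built on Q-functions.

We give a short proof which needs neither, and which removes both provisos.
The G-functions are replaced by the integrality of CM points and one linear
form in two logarithms. The point-counting reduces to one determinant and a
compactness argument.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this note is to prove the main theorem of Binyamini and Masser
\cite{BM} with fewer and more classical tools. The proof uses only the
behaviour of the period matrix at a single cusp, so it also gives a more
general statement.

\subsection{The effectivity problem}

Let $\Ag$ be the moduli space of principally polarized abelian varieties of
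dimension $g$. Its special points correspond to the varieties $A$ with complex
multiplication (CM), meaning that $\End(A)\otimes\Q$ contains a commutative
semisimple algebra of dimension $2g$. By the Andr\'e-Oort conjecture for
$\Ag$, proved by Pila and Tsimerman \cite{PT} for $g=2$ and by Tsimerman
\cite{T} in general, a curve which is not itself special contains only
finitely many special points. These proofs do not locate the points, because
they rely on the Brauer-Siegel and Pila-Wilkie theorems.

For curves in a product of two modular curves, Andr\'e's finiteness theorem
\cite{A2} was made effective by K\"uhne \cite{K} and by Bilu, Masser and
Zannier \cite{BMZ}. The first effective result beyond products of modular
curves was that of \cite{BM}.

\subsection{Statement of the main result}

Let $V\subset\Ag$ be a closed irreducible curve defined over $\Qb$. Adding a
level $3$ structure and normalizing, we obtain a smooth projective curve $C$,
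a finite set $\Sigma\subset C$, and a principally polarized abelian scheme $A$
over $B=C\setminus\Sigma$ whose moduli map $B\to V$ is finite and surjective.
At each point of $\Sigma$ the reduction of $A$ is bad and semistable. We say
that $V$ has \emph{multiplicative degeneration} if at some $P\in\Sigma$ the
toric part of the reduction has dimension $g$. This property is unchanged when
$C$ is replaced by a finite cover.

\begin{Thm}\label{thm:main}
Let $V\subset\Ag$ be a non-special curve, defined over $\Qb$, with
multiplicative degeneration. Then the set of special points of $V$ is finite
and can be determined effectively.
\end{Thm}

\begin{Cor}\label{cor:hilbert}
The same conclusion holds for every non-special, non-compact curve
$V\subset\Ag$, defined over $\Qb$, which lies in a Hilbert modular variety.
\end{Cor}

\begin{proof}
As $V$ is not compact there is a point $P\in\Sigma$. After passing to a finite
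cover, a totally real field of degree $g$ acts on $A$ up to isogeny. It
therefore acts on the space of rational characters of the toric part at $P$.
This space is non-zero and has dimension at most $g$, so its dimension is $g$.
\end{proof}

The main theorem of \cite{BM} is Corollary~\ref{cor:hilbert} under two further
assumptions: that $g=2$ or $g>2$ is odd, and that the generic fibre of $A$ is
simple.

\begin{Rem}
The Jacobian of $y^2=x(x-1)(x-u)(x-u^2)(x-u^4)$ has generic endomorphism ring
$\Z$ and multiplicative reduction at $u=\infty$. In \cite{BM} its simple CM
fibres are shown to be effectively determined. Theorem~\ref{thm:main} covers
the non-simple ones too.
\end{Rem}

\subsection{Comparison to earlier results}

The argument of \cite{BM} has five main ingredients: a height bound from
Andr\'e's theory of G-functions \cite[Ch.~X]{A1}, the endomorphism estimates
of Masser and W\"ustholz \cite{MW}, the height bound for CM period matrices of
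\cite{PT}, the Ax-Lindemann theorem, and an effective counting theorem based
on Q-functions. We keep only the second. Our one additional deep input is
Baker's inequality, for two logarithms.

The counting in \cite{BM} can now be done with Binyamini's effectively
o-minimal structure \cite{Bi}. The G-function method has been extended by Daw
and Orr \cite{DO} and by Papas, who combined it with \cite{MW} and effective
counting for certain curves in products of modular curves. See Fowler
\cite{F} for an account of this and for another approach to plane curves. Very
recently the exclusion of Landau-Siegel zeros has been announced \cite{O},
with consequences for effective Brauer-Siegel \cite{Bk}. Together with
\cite{Bi} this addresses both sources of ineffectivity in \cite{T}; compare
the survey \cite{Pi}. That route is much more general than ours, but it also
needs the averaged Colmez conjecture, Ax-Lindemann and the estimates of Masser
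and W\"ustholz.

Several ideas below are borrowed. The overall strategy is that of Pila and
Zannier \cite{PZ}, and the determinant is that of Bombieri and Pila \cite{BP}.
We follow \cite{BM} in feeding a height bound on the curve into \cite{MW}.
Linear forms in logarithms are used at a cusp in \cite{K,BMZ}, following a
transcendence argument in \cite{A2}. That CM points stay $p$-adically away
from a multiplicative cusp is already exploited in \cite[Ch.~X]{A1}.

\subsection{Overview of the proof}

We construct a function $t$ on $C$ which plays the role of the $j$-invariant:
its only pole is $P$, and its values at CM points are algebraic integers. Let
$x$ be a CM point of degree $d$, and let $Y$ be the logarithm of the largest
absolute value of a conjugate of $t(x)$. By integrality, $Y$ bounds the height
of $x$. By \cite{MW}, the period matrices of the conjugates of $x$ then have
logarithmic height $O(\log(dY))$.

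On the other hand, some conjugate of $x$ is exponentially close to the cusp in
terms of $Y$. At that conjugate, an integer combination of the entries of the
period matrix is exponentially close to a fixed number
$(\log\gamma)/2\pi i$ with $\gamma$ algebraic. Baker's inequality now gives
$Y\ll\log d$. This replaces the bound from G-functions, which is polynomial in
$d$.

It remains to bound $d$. Since $Y\ll\log d$, many conjugates cluster in a disc
of radius $d^{-1/3}$, and their period matrices must then satisfy a polynomial
equation of bounded degree. We need a bound for the number of its solutions
which is uniform up to the cusp. After rescaling, the two functions involved
converge at the cusp to a linear function and an exponential, so the bound
follows from compactness.

\subsection{Contents of this note}

Section~\ref{sec:cusp} describes the period matrix near $P$.
Section~\ref{sec:height} proves the height bound, and section~\ref{sec:count}
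bounds the degree and completes the proof.

As in \cite{BM}, we regard $V$ as given by the abelian variety $A$ over
$\Qb(C)$. ``Effective'' means computable by an algorithm from equations for
$A$. We freely use exact computation with varieties, divisors and Puiseux
series over $\Qb$, and the numerical evaluation of period integrals to any
prescribed precision. All constants implied by $\ll$ and $O(\cdot)$ are
effective. We write $h$ for the absolute logarithmic height, $h_F$ for the
stable Faltings height, $e(u)=\exp(2\pi iu)$, and $S[a]=a^{\rm T}Sa$.

\section{The period matrix near the cusp}\label{sec:cusp}

Let $z\in\Qb(C)$ be a local parameter at $P$, and write $z=e(w)$. Since the
reduction at $P$ is multiplicative, there is a symplectic basis of homology in
which the monodromy around $P$ is
$T=\left(\begin{smallmatrix}I&S\\0&I\end{smallmatrix}\right)$, with $S$ a
positive definite symmetric integer matrix. For large $\Im w$ the period
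matrix is then
\begin{equation}\label{eq:tau}
  \tau(w)=Sw+\Phi(z),\qquad \Phi\text{ holomorphic at }z=0.
\end{equation}
Indeed, for $a\in\Z^g$ the function $e(\tau[a])$ is holomorphic, bounded and
non-vanishing on a punctured $z$-disc, so it is a power of $z$ times a unit.
Numerical integration determines the integer matrix $S$ exactly. With Cauchy's
formula it also gives $\Phi$ near $0$ to any precision.

\subsection{Theta functions}

For $m=(a,b)\in\Q^g\times\Q^g$ put
\[
  \theta_m(u,\tau)=\sum_{n\in\Z^g}
  e\bigl(\tfrac12\tau[n+a]+(n+a)\cdot(u+b)\bigr).
\]
On $\C^g/(\tau\Z^g+\Z^g)$ let $\Theta$ be the divisor of $\theta_0$, and let
$p_m$ be the torsion point $\tau a+b$. The divisor $\Theta_m$ of $\theta_m$ is
the translate of $\Theta$ by $-p_m$. For $m'=(a',b')$ the series gives
\[
  (\theta_m/\theta_0)(u+p_{m'})=e(-a'\cdot b)\,(\theta_{m+m'}/\theta_{m'})(u),
\]
and $\theta_{m+m'}=e(a\cdot b')\theta_m$ when $m'$ is integral. So if $Nm$ is
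integral, $\varphi_m=(\theta_m/\theta_0)^N$ is a rational function on the
abelian variety, and
\begin{equation}\label{eq:phi}
  \operatorname{div}\varphi_m=N\Theta_m-N\Theta,\qquad
  \prod_{j=0}^{N-1}\varphi_m(u+jp_m)=\pm1.
\end{equation}
Given the symmetric divisor $\Theta$ and the point $p_m$, these conditions
determine $\varphi_m$ up to a $2N$-th root of unity. Hence $\varphi_m$ is
defined over the algebraic closure of any field of definition of the polarized
variety.

As $\Im w\to\infty$ we have $\theta_0(0,\tau(w))\to1$, so we may put
\[
  \vartheta_m=\theta_m(0,\tau(w))/\theta_0(0,\tau(w)).
\]
Applying \eqref{eq:phi} to the generic fibre of $A$ shows the classical fact
that $\vartheta_m$ is algebraic over $\Qb(C)$. It also gives a finite list of
candidates for $\vartheta_m$, from which numerical evaluation selects the
right one. Let $\cM=\{0,\frac16,\dots,\frac56\}^{2g}$. Replacing $C$ by a
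finite cover, and $P$ by a suitable point above it, we assume from now on that
$\vartheta_m\in\Qb(C)$ for all $m\in\cM$.

\begin{Lem}\label{lem:alg}
The Taylor coefficients of the functions $e(\Phi_{ij}(z))$ at $z=0$ are
algebraic and can be computed exactly.
\end{Lem}

\begin{proof}
Let $\epsilon_1,\dots,\epsilon_g$ be the standard basis of $\Z^g$. Let $a$ run
over the vectors $(\epsilon_i+\epsilon_j)/N$ with $i\le j$, where $N$ is so
large that $S[a+n]>S[a]$ for all non-zero $n\in\Z^g$. The $\Phi_{ij}$ are
rational linear combinations of the $\Phi[a]$. By \eqref{eq:tau},
\[
  \vartheta_{(a,0)}=z^{S[a]/2}\,e(\tfrac12\Phi[a])\,\frac{U_a}{U_0},\qquad
  U_a=1+\sum_{n\ne0}z^{(S[a+n]-S[a])/2}\,
  e\bigl(\tfrac12\Phi[a+n]-\tfrac12\Phi[a]\bigr).
\]
The Puiseux series of $\vartheta_{(a,0)}$ has computable algebraic
coefficients. Suppose that the series $e(r\Phi_{ij})$, $r\in\Q$, have
computable algebraic coefficients in orders less than $\nu$, which is vacuous
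for $\nu=0$. The exponents of $z$ in the sums are positive and tend to
infinity, so $U_a/U_0$ has such coefficients in all orders at most $\nu$. The
same then holds for the $e(\frac12\Phi[a])$, and hence for the
$e(r\Phi_{ij})$. The lemma follows by induction on $\nu$.
\end{proof}

\subsection{A non-constant combination of periods}

The next lemma is the only place where we use that $V$ is not special. It
proves directly the small part of the theory of bi-algebraic subvarieties
\cite{UY} that we need.

\begin{Lem}\label{lem:ell}
There is a linear form $\ell$ with integer coefficients in the entries of a
symmetric matrix such that $\ell(S)=0$ and $\ell(\Phi(z))$ is not constant.
\end{Lem}

\begin{proof}
Suppose not. Then $\tau(w)$ lies on the line $\Lambda=\Phi(0)+\C S$, and so do
all its analytic continuations. Identify a matrix $\tau$ with the column span
of $\left(\begin{smallmatrix}\tau\\I\end{smallmatrix}\right)$. As $S$ is
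invertible, the closure of $\Lambda$ in the Grassmannian is
$\Lambda\cup\{W\}$, where $W=\ker(T-1)=\operatorname{im}(T-1)$. Each element
of the monodromy group $\Gamma\subset{\rm Sp}_{2g}(\Z)$ maps infinitely many
points of $\Lambda$ into $\Lambda$, so it preserves this closure.

The action of $\Gamma$ is semisimple \cite[4.2.6]{D}. If $\Gamma$ preserved
$W$, it would preserve a complement $W'$. Then $(T-1)W'\subset W\cap W'=0$, so
$W'\subset W$, which is absurd. Hence $\gamma W\in\Lambda$ for some
$\gamma\in\Gamma$.

The subspace $\gamma W$ is defined over $\Q$, so $\Lambda$ contains a rational
matrix $\tau_0$. Thus $\Lambda$ meets the Siegel space in
$\{\tau_0+uS:\Im u>0\}$. This is the translate by $\tau_0$ of the half-plane
attached to the embedding
\[
  {\rm GL}_2\to{\rm GSp}_{2g},\qquad
  \begin{pmatrix}a&b\\c&d\end{pmatrix}\mapsto
  \begin{pmatrix}aI&bS\\cS^{-1}&dI\end{pmatrix},
\]
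which is defined over $\Q$. Its image in $\Ag$ is therefore a special curve.
This curve shares infinitely many points with $V$, so it equals $V$, a
contradiction.
\end{proof}

By Lemma~\ref{lem:alg} we can find such an $\ell$: expand $e(\ell(\Phi))$ for
a basis of the forms vanishing on $S$ until a non-constant term appears. We
obtain
\begin{equation}\label{eq:ell}
  \ell(\tau(w))=\xi+z^\mu f(z),\qquad e(\xi)\in\Qb,\quad f(0)\ne0,
\end{equation}
where $f$ is holomorphic at $0$, and both $e(\xi)$ and the integer $\mu\ge1$
are known exactly.

\section{Avoiding G-functions}\label{sec:height}

We use the following three published results. All constants in them are
effective.

\smallskip\noindent
{\bf (E)} (Masser-W\"ustholz \cite[pp.~642, 650]{MW}; see also \cite{GR}.)
Let $A_0$ be a principally polarized abelian variety of dimension $g$ over a
number field of degree $d$, with Rosati involution $\dagger$. The discriminant
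of the form $\Tr(\alpha\beta^\dagger)$ on $\End_{\Qb}(A_0)$, the trace being
taken on $H_1$, is at most $c(g)\max(d,h_F(A_0))^{\kappa(g)}$.

\smallskip\noindent
{\bf (H)} (Bost-David, Pazuki \cite[Corollary~1.3]{Pa}.) If $\tau$ is a period
matrix of such an $A_0$, and $h_\Theta$ is the height of the projective point
$(\theta_m(0,\tau))_{m\in\cM}$, then $h_F(A_0)\le c(g)(1+h_\Theta)$.

\smallskip\noindent
{\bf (B)} (Baker \cite[Theorem~3.1]{Ba}, for the form
$2\beta\log(-1)-\log e(\xi)$.) If $e(\xi)$ is algebraic and $\beta\ne\xi$ is
algebraic of degree at most $n$, then
$\log|\beta-\xi|\ge-c(\xi,n)(1+h(\beta))$.

\subsection{Integrality of CM points}

\begin{Lem}\label{lem:int}
One can compute a non-constant $t\in\Qb(C)$, with $P$ as its only pole and
vanishing on $\Sigma\setminus\{P\}$, such that $t(x)$ is an algebraic integer
whenever $A_x$ has CM.
\end{Lem}

\begin{proof}
Start with any non-constant $t$ whose only pole is $P$. Let $\cM'$ be the set
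of $m=(a,b)\in\cM$ with $a\ne0$. For such $m$ the theta series shows that
$\vartheta_m$ vanishes at $P$. If $\vartheta_m$ is not identically zero, the
only pole of $t$ is thus a pole of $1/\vartheta_m$, so $t$ is integral over
$\Qb[1/\vartheta_m]$. After multiplying $t$ by a positive integer, we may
assume that it is integral over $\overline\Z[1/\vartheta_m]$ for all these
$m$, where $\overline\Z$ is the ring of algebraic integers.

Suppose that $A_x$ has CM, so that $x$ is algebraic, and let $v$ be a finite
place of $\Qb$. We claim that $1/\vartheta_m(x)$ is $v$-integral for some
$m\in\cM'$. Continue $\tau$ analytically to $x$, and consider $\Theta$, $p_m$
and $\varphi_m$ on $A_x$, with $N=6$. By \cite{ST}, these are defined over a
number field over which $A_x$ extends to an abelian scheme at $v$. The order
of $\varphi_m$ along the special fibre is invariant under translation, so it
is zero by the product in \eqref{eq:phi}. Hence the polar divisor of
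$1/\varphi_m$ on the abelian scheme is supported on the closure of $\Theta_m$.
It follows that $1/\varphi_m(0)=\vartheta_m(x)^{-6}$ is $v$-integral as soon
as the reduction of $p_m$ does not lie on the reduction $\overline\Theta$ of
$\Theta$.

Choose $r\in\{2,3\}$ different from the residue characteristic. The $m\in\cM$
congruent to $(r\epsilon_1/6,0)$ modulo $r^{-1}\Z^{2g}$ belong to $\cM'$, and
the corresponding $p_m$ reduce to a full coset of the $r$-torsion. The divisor
$\overline\Theta$ defines a principal polarization, so it contains no such
coset. Indeed, the pull-backs under $[r]$ of its translates by $r$-torsion
points span the linear system $|[r]^*\overline\Theta|$, because the theta
group acts irreducibly \cite[\S1, Theorem~2]{Mu}, and this system has no base
point by Lefschetz's theorem. This proves the claim.

Thus $t(x)$ is an algebraic integer. Finally, replace $t$ by a non-constant
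polynomial in $t$ with integer coefficients which vanishes on
$\Sigma\setminus\{P\}$.
\end{proof}

\subsection{Heights of period matrices}

The following lemma needs no fundamental domain and no simplicity assumption.

\begin{Lem}\label{lem:period}
Let $A_0$ be as in {\rm (E)} and have CM, and put $H=\max(1,h_F(A_0))$. There
is a number field $L\subset\C$ of degree at most $(2g)!$ with the following
property. Let $\tau$ be a period matrix of a Galois conjugate of $A_0$, and
let $R\ge2$ bound the absolute values of the entries of $\tau$ and
$(\Im\tau)^{-1}$. Then the entries of $\tau$ lie in $L$ and have height
$\ll\log(dHR)$.
\end{Lem}

\begin{proof}
Put $|\alpha|^2=\Tr(\alpha\alpha^\dagger)$, a positive integer for each
endomorphism $\alpha\ne0$. By (E) and Minkowski's second theorem,
$\End(A_0)\otimes\Q$ has a basis of endomorphisms $\alpha_i$ with
$|\alpha_i|\ll(dH)^\kappa$. The discriminant of the characteristic polynomial
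of $\sum n_i\alpha_i$ on $H_1$ is a polynomial in the $n_i$ of degree less
than $4g^2$. It is not zero, because a generator of a commutative semisimple
subalgebra of dimension $2g$ has distinct eigenvalues. So it is non-zero at
some integers $0\le n_i\le4g^2$. This gives an endomorphism $\alpha$ with $2g$
distinct eigenvalues and $|\alpha|\ll(dH)^\kappa$. Let $L$ be the field
generated by these eigenvalues.

Galois conjugation preserves $|\alpha|$ and the characteristic polynomial of
$\alpha$. Let $X$ be the integer matrix of the conjugate of $\alpha$ in the
lattice basis formed by the columns of $(\tau\ I)$. Then $|\alpha|$ is the
Hilbert-Schmidt norm of $X$ for the Euclidean metric
$\bar u^{\rm T}(\Im\tau)^{-1}u$ on $\C^g$. The Gram matrix of our basis has
determinant $1$ and entries $O(R^3)$. So the entries of $X$ are at most
$(dHR)^{O(1)}$ in absolute value.

We have $(\tau\ I)X=X'(\tau\ I)$, where $X'$ is the action on $\C^g$. So the
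row space of $(\tau\ I)$ is stable under $X$, and is spanned by $g$ left
eigenvectors of $X$. For the eigenvector with eigenvalue $\lambda$ we may take
a non-zero row of the adjugate of $X-\lambda I$. These $g$ rows form a matrix
$(E_1\ E_2)$ with entries in $L$ of height $\ll\log(dHR)$, and
$\tau=E_2^{-1}E_1$.
\end{proof}

\subsection{The height bound}

Fix a number field $k$ over which $C$, $P$, $\Sigma$, $A$, $z$ and $t$ are
defined. For convenience we take $[k:\Q]\ge3$. For each embedding
$\sigma\colon k\to\C$ the conjugate family on $C^\sigma$ has multiplicative
reduction at $P^\sigma$. Also $V^\sigma$ is not special, since Galois
conjugates of special curves are special. So \eqref{eq:tau} and \eqref{eq:ell}
hold on each $C^\sigma$, with its own $S,\Phi,\ell,\xi,\mu,f$. We omit
$\sigma$ from this notation.

Compute $y_0\ge3$ such that on every $C^\sigma$ the function $z$ is a
coordinate on a neighbourhood of a closed disc $|z|\le\exp(-2\pi(y_0-2))$
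about $P^\sigma$. We require that this disc contain no zero of $t$ or $f$, and
that $\Im\tau(w)-I$ be positive definite for $\Im w\ge y_0-2$. For these $w$,
\begin{equation}\label{eq:size}
  \text{the entries of $\tau(w)$ and $(\Im\tau(w))^{-1}$ are }O(|w|),\qquad
  \log|t|=2\pi(\deg t)\Im w+O(1).
\end{equation}
We call the smaller open discs $|z|<\exp(-2\pi y_0)$ the \emph{cusp discs}.

From now on let $x\in B(\Qb)$ be such that $A_x$ has CM, and put
$d=[k(x):\Q]\ge3$. The embeddings of $k(x)$ into $\C$ give $d$ distinct points
$x'$ in the disjoint union of the $C^\sigma(\C)$, which we call the conjugates
of $x$. Put
\[
  Y=\max\bigl(1,\ \max_{x'}\log|t(x')|\bigr).
\]
By Lemma~\ref{lem:int} we have $h(t(x))\le Y$. Each $\vartheta_m$ is algebraic
over $\Qb(t)$, so the theta height of $A_x$ is $\ll1+h(t(x))$. Hence
$h_F(A_x)\ll Y$ by (H), and Lemma~\ref{lem:period} applies to $A_x$ with
$H\ll Y$. Let $L$ be the field it provides.

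\begin{Prop}\label{prop:height}
We have $Y\ll\log d$.
\end{Prop}

\begin{proof}
The function $t$ is bounded outside the cusp discs. So we may assume that
$Y=\log|t(x')|$ for a conjugate $x'$ in a cusp disc, say $z(x')=e(w)$ with
$|\Re w|\le\frac12$. By \eqref{eq:size} we have $Y\ll\Im w\ll Y$. By
Lemma~\ref{lem:period} with $R\ll Y$, the number $\beta=\ell(\tau(w))$ lies in
$L$ and $h(\beta)\ll\log(dY)$. By \eqref{eq:ell} and the choice of $y_0$,
\[
  0<|\beta-\xi|\ll\exp(-2\pi\Im w).
\]
Now (B) gives $Y\ll\Im w\ll\log d+\log Y$, and hence $Y\ll\log d$.
\end{proof}

\section{Effective point-counting}\label{sec:count}

\subsection{Counting zeros up to the cusp}

By a \emph{chart} we mean a holomorphic map from a neighbourhood of the disc
$|s|\le2$ to some $B^\sigma(\C)$, together with a branch $\tau$ of the period
matrix along it. We call $|s|\le1$ the \emph{inner disc}. We use only the
following charts.
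\begin{itemize}
\item[(i)] For each $\sigma$ and each real $y\ge y_0$, the chart $w=iy+s$,
  with $\tau$ given by \eqref{eq:tau}.
\item[(ii)] A fixed finite set of coordinate discs whose inner discs cover the
  part of $\{|t|\ge\frac12\}$ outside the cusp discs. This part is compact,
  and it avoids the conjugates of $\Sigma$ by Lemma~\ref{lem:int}. Here $\tau$
  is a fixed analytic continuation of \eqref{eq:tau}.
\end{itemize}
In each chart we consider the two functions $F=\tau_{11}$ and $G=\ell(\tau)$
of $s$.

\begin{Lem}\label{lem:zeros}
For each $D$ one can compute a number $Z(D)$ with the following property. In
every chart, and for every non-zero complex polynomial $Q$ of degree less than
$D$ in each variable, $Q(F,G)$ has at most $Z(D)$ zeros in the inner disc.
\end{Lem}

\begin{proof}
The assertion is unaffected by invertible affine changes of $F$ and of $G$. In
a chart of type (i), put $\lambda=\exp(-2\pi y)$, so that $z=\lambda e(s)$. By
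\eqref{eq:tau} and \eqref{eq:ell} we may replace $F$ and $G$ by
\[
  F_\lambda(s)=S_{11}s+\Phi_{11}(\lambda e(s)),\qquad
  G_\lambda(s)=e(\mu s)f(\lambda e(s)).
\]
These formulas make sense on the compact interval
$0\le\lambda\le\exp(-2\pi y_0)$, including $\lambda=0$, and for all $s$ with
$\Im s\ge-2$.

For each such $\lambda$ the function $G_\lambda$ is non-constant with period
$1$, while $F_\lambda(s+1)=F_\lambda(s)+S_{11}$ with $S_{11}>0$. If
$Q(F_\lambda,G_\lambda)$ vanished identically, the polynomial
$Q(\,\cdot\,,G_\lambda(s))$ would have infinitely many roots for every $s$,
forcing $Q=0$. So $F_\lambda$ and $G_\lambda$ are algebraically independent.
By analytic continuation, so are $F$ and $G$ in the charts of type (ii).

Normalize the coefficient vector of $Q$ to have length $1$. Then $(Q,\lambda)$
ranges over a compact set, so there are $\eta,\eta'>0$ such that every
$q=Q(F_\lambda,G_\lambda)$ satisfies
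\[
  \max_{|s|\le1}|q|\ge\eta,\qquad\max_{|s|\le2}|q|\le\eta'.
\]
We can evaluate $q$ to any precision and bound its derivatives with respect to
$(Q,\lambda,s)$. So evaluation on finer and finer grids eventually certifies
such $\eta$ and $\eta'$. The finitely many charts of type (ii) are treated in
the same way, without the parameter $\lambda$.

For $|s_0|\le1$ the Blaschke factor $2(s-s_0)/(4-\bar s_0s)$ has modulus $1$
on $|s|=2$, and modulus at most $4/5$ on the inner disc. If $q$ has $Z$ zeros
in the inner disc, we divide by the corresponding factors and apply the
maximum principle. This gives $\eta\le(4/5)^Z\eta'$, which bounds $Z$.
\end{proof}

\subsection{The degree bound}

\begin{Prop}\label{prop:degree}
We have $d\ll1$.
\end{Prop}

\begin{proof}
We first find a cluster of conjugates. We may assume $t(x)\ne0$, since $t$ has
finitely many zeros. Then $\prod_{x'}|t(x')|\ge1$ by Lemma~\ref{lem:int}. If
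$d'$ conjugates satisfy $|t(x')|\ge\frac12$, it follows that
$d'Y\ge(d-d')\log2$, so $d'\gg d/Y$. By \eqref{eq:size} these conjugates are
covered by the inner discs of $O(Y)$ charts, namely those of type (ii) and
those of type (i) with $y-y_0\in\Z$ and $y\ll Y$.

Put $\rho=d^{-1/3}$, and cover each inner disc by $O(\rho^{-2})$ discs of
radius $\rho$ centred in it. One of these discs, with centre $s_0$ say,
contains a set $\cS$ of points of the inner disc which map to conjugates of
$x$, with
\begin{equation}\label{eq:cluster}
  \#\cS\gg\frac{d\rho^2}{Y^2}\gg\frac{d^{1/3}}{(\log d)^2}.
\end{equation}
We work in this chart. By \eqref{eq:size}, Lemma~\ref{lem:period} and
Proposition~\ref{prop:height}, there is an effective constant $c$ such that
$|F|,|G|\le d^c$ on $|s|\le2$, and such that for $s\in\cS$ the numbers $F(s)$
and $G(s)$ lie in $L$ and have height at most $c\log d$.

Next we show that the cluster lies on one algebraic curve. Fix an integer
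$D\geq1$ with
\begin{equation}\label{eq:D}
  D^2-1>12\,(1+(2g)!)(1+c)\,D.
\end{equation}
Put $n=D^2$, and let $u_1,\dots,u_n$ be the monomials $F^iG^j$ with
$0\le i,j<D$. For $s_1,\dots,s_n\in\cS$ let $\Delta=\det(u_i(s_j))\in L$. The
function
\[
  \zeta\mapsto\det\bigl(u_i(s_0+\zeta(s_j-s_0))\bigr)
\]
is holomorphic and bounded by $n!\,d^{2cDn}$ on $|\zeta|\le1/\rho$. Expanding
the $u_i$ in Taylor series shows that it vanishes at $0$ to order at least
$0+1+\dots+(n-1)$. So the Schwarz lemma gives
\[
  \log|\Delta|\le\log n!+2cDn\log d-\tfrac16n(n-1)\log d.
\]
Estimating the determinant at each place of $L$ gives
$h(\Delta)\le\log n!+2cDn\log d$. If $\Delta\ne0$, then
$\log|\Delta|\ge-(2g)!\,h(\Delta)$ by Liouville's inequality. Since
$\log n!\le2Dn\log d$, these three inequalities contradict \eqref{eq:D}.

So all such determinants vanish, and the vectors $(u_1(s),\dots,u_n(s))$ with
$s\in\cS$ lie in a hyperplane. In other words, $Q(F,G)$ vanishes on $\cS$ for
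some non-zero $Q$ of degree less than $D$ in each variable. By
Lemma~\ref{lem:zeros} we have $\#\cS\le Z(D)$, and \eqref{eq:cluster} bounds
$d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Every special point of $V$ is the image of a point $x\in B(\Qb)$ such that
$A_x$ has CM. By Propositions~\ref{prop:height} and~\ref{prop:degree}, $t(x)$
is an algebraic integer whose degree and conjugates are effectively bounded.
So $x$ belongs to a finite set which we can list.

It remains to decide, for each $x$ in the list, whether $A_x$ has CM. This is
known to be possible (compare \cite{L}), and can be done as follows. Choose a
period matrix $\tau$ of $A_x$. If $A_x$ has CM, the proof of
Lemma~\ref{lem:period} shows that the row space of $(\tau\ I)$ is stable under
an integer matrix with distinct eigenvalues and effectively bounded entries.
The points of the Siegel space with this property form a computable finite
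set, and all of them have CM. So if $A_x$ does not have CM, computing $\tau$
precisely enough shows that it lies outside this set. If $A_x$ does have CM, a
search through the morphisms $A_x\to A_x$ over $\Qb$ finds an endomorphism
with $2g$ distinct eigenvalues. We run the two procedures in parallel, and
exactly one of them stops. \qed

\end{document}
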